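\documentclass[a4paper,10pt,leqno]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{{\bf Remark}}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf A}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\n}{\nabla}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\ma}{\mathsf a}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname*{osc}}

\begin{document}

\title{Continuity of the time derivative for degenerate\\ quasi-linear parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
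\maketitle

\begin{abstract}
We prove that in two space dimensions every weak solution to $u_t-\Delta_pu=f(x)$, with $p>2$ and $f$ H\"older continuous, is of class $C^{1,\alpha}$ jointly in space and time. In any dimension, and for a general class of divergence type operators, we show that $u_t$ is continuous except possibly at saddle points where the solution oscillates faster than $r^{p/(p-1)}$. In particular it is continuous across the free boundary of a nonnegative solution, and it is continuous everywhere whenever the elliptic $C^{p'}$-conjecture holds.
\end{abstract}

\section{Introduction and main results}

This paper is concerned with the smoothness in time of local weak solutions to degenerate parabolic equations of $p$-Laplace type. The spatial gradient of such solutions has been understood for forty years (see the monograph \cite{DiB}). Our subject is the remaining component of the space-time gradient.

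Let $\Om\subset\R^N$ be open, $T>0$ and $\Om_T=\Om\times(0,T)$. We consider the equation
\begin{equation}\label{e0}
u_t-\div\A(\n u)=f(x),\qquad (x,t)\in\Om_T .
\end{equation}
Here and below $p>2$, $p'=\frac p{p-1}$, the function $f$ is continuous, and $\A\in C^1(\R^N;\R^N)$ satisfies, with $\mu=0$, the structure conditions
\begin{equation}\label{str}
\langle\partial\A(z)\xi,\xi\rangle\ge c_0(\mu+|z|)^{p-2}|\xi|^2,\qquad
|\partial\A(z)|\le c_1(\mu+|z|)^{p-2},\qquad z,\xi\in\R^N .
\end{equation}
Positive values of $\mu$ will occur only in approximations. The model case is $\A(z)=|z|^{p-2}z$, that is,
\begin{equation}\label{model}
u_t-\Delta_pu=f(x).
\end{equation}
A weak solution is a function $u\in L^p_{loc}\big((0,T);W^{1,p}_{loc}(\Om)\big)\cap C\big((0,T);L^2_{loc}(\Om)\big)$ which satisfies \eqref{e0} in the sense of distributions.

DiBenedetto and Friedman \cite{DF} proved that $\n u$ is H\"older continuous. Liskevich, Skrypnik and Sobol \cite{LSS} obtained gradient bounds for general equations whose coefficients belong to form bounded and Kato-type classes, and Kuusi and Mingione \cite{KM} established pointwise bounds by Riesz potentials. In these works the time derivative is treated as a distribution. That it is a locally integrable function was shown by Lindqvist \cite{Lin}; for further integral estimates see \cite{CM,FS}. Only recently Lee, Lian, Yun and Zhang \cite{LLYZ} proved, by Bernstein's method, that $u_t$ is locally bounded (see also \cite{HLZ} for the inhomogeneous equation). As far as we know this is the best result available. It leaves open a basic question: is a weak solution continuously differentiable, so that every term of the equation is a continuous function?

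The obstacle is easy to describe. The function $w=u_t$ formally solves
\begin{equation}\label{lin0}
w_t=\div\big(\partial\A(\n u)\n w\big),
\end{equation}
and the coefficients vanish where $\n u=0$. The spatial derivatives of $u$ solve the same equation when $f=0$, but they control its ellipticity: where one of them is large, \eqref{lin0} is nondegenerate. The proof in \cite{DF} rests on this fact, and $u_t$ has no such pointwise property.

To formulate our results we introduce the set
\[
\Sigma=\Big\{(x,t)\in\Om_T:\ \n u(x,t)=0\ \text{ and }\ \lim_{r\to0}r^{-p'}\osc_{B_r(x)}u(\cdot,t)=\infty\Big\}.
\]
We call $u_t$ continuous at a point if its essential oscillation over shrinking neighbourhoods of this point tends to zero. Since $u$ and $\n u$ are continuous, $u$ is then differentiable at that point as a function of $(x,t)$.

Our first result holds in every dimension and for every $\A$.

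\begin{theorem}\label{T1}
Let $u$ be a weak solution to \eqref{e0}. Then $u_t$ is locally bounded, and it is continuous at every point of $\Om_T\setminus\Sigma$. For every $t\in(0,T)$ the section $\{x:(x,t)\in\Sigma\}$ has Lebesgue measure zero and contains no point of local maximum or minimum of $u(\cdot,t)$.
\end{theorem}

The next theorem gives H\"older continuity under a condition on the stationary homogeneous equation alone:
\begin{quote}
{\bf (G)} there exist $\sigma\in(\frac1{p-1},1]$ and $c_2>0$ such that every weak solution to $\div\A(\n h)=0$ in a ball $B_r$ satisfies
\[
\osc_{B_{\rho r}}\n h\le c_2\,\rho^{\sigma}\sup_{B_r}|\n h|,\qquad 0<\rho<1 .
\]
\end{quote}
We use the cylinders $Q_r^\la(x_0,t_0)=B_r(x_0)\times(t_0-\la^{2-p}r^2,t_0]$ and $Q_r=Q^1_r(0,0)$.

\begin{theorem}\label{T2}
Let $\A$ satisfy {\rm(G)}, let $f\in C^\beta_{loc}(\Om)$ with $0<\beta<1$, and let $u$ be a weak solution to \eqref{e0}. Then $u\in C^{1,\alpha}_{loc}(\Om_T)$ with respect to all the variables $(x,t)$. If $u$ is a solution in a neighbourhood of $\overline Q_1$, with $|\n u|\le\frac12$ in $Q_1$ and $\|f\|_{C^\beta(B_1)}\le1$, then
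\begin{equation}\label{main-est}
\|u_t\|_{C^\alpha(Q_{1/4})}\le\g .
\end{equation}
The constants $\alpha\in(0,1)$ and $\g$ depend only on $N,p,c_0,c_1,c_2,\sigma$ and $\beta$.
\end{theorem}

For the $p$-Laplacian in the plane, (G) is a known theorem for every $p>2$. The optimal exponent was found by Iwaniec and Manfredi \cite{IM}; for the uniform estimate with an exponent $\sigma>\frac1{p-1}$ see \cite{BK} and \cite{ATU}. A closely related statement is the \emph{$C^{p'}$-conjecture}, which asserts that every weak solution $v$ with $\Delta_pv\in L^\infty$ belongs to $C_{loc}^{1,\frac1{p-1}}$. It was proved for $N=2$ by Ara\'ujo, Teixeira and Urbano \cite{ATU}. For each $N\ge3$ it has recently been proved for $p$ close to $2$ by Lee and Lee \cite{LL}, and for large $p$ by Ma, Wang and Zhu \cite{MWZ}; see also the preprint \cite{Gap}, which we do not use.

\begin{corollary}\label{C1}
Let $u$ be a weak solution to \eqref{model}.
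\begin{itemize}
\item[\rm(i)] If $N=2$ and $f$ is locally H\"older continuous, then $u\in C^{1,\alpha}_{loc}(\Om_T)$ for every $p>2$. In particular, $u_t$ and $\Delta_pu$ are locally H\"older continuous.
\item[\rm(ii)] If the $C^{p'}$-conjecture holds for the pair $(N,p)$, then $u\in C^1(\Om_T)$. By \cite{LL,MWZ} this covers, in every dimension, all $p$ sufficiently close to $2$ and all sufficiently large $p$.
\item[\rm(iii)] For all $N$ and $p>2$, if $u\ge0$, then $u_t$ is continuous and vanishes at every zero of $u$, in particular at every point of the free boundary.
\end{itemize}
\end{corollary}

\begin{proof}
Assertion (i) is Theorem~\ref{T2}. For every $t$ the function $\Delta_pu(\cdot,t)$ is locally bounded (see \eqref{slice} below). Hence the conjecture implies $\Sigma=\emptyset$, and (ii) follows from Theorem~\ref{T1}. A zero of a nonnegative solution is a point of minimum, so (iii) also follows from Theorem~\ref{T1}.
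\end{proof}

Finally, the same estimates yield a Liouville theorem which needs no additional assumption.

\begin{theorem}\label{T3}
Let $u$ be a weak solution to \eqref{e0} with $f=0$ in $\R^N\times(-\infty,0)$ such that $|\n u|^{p-1}\le C(1+|x|+|t|^{1/p'})$. Then $u_t$ is constant.
\end{theorem}

\begin{remark}
We do not prove that $u\in C^1$ for all $N\ge3$ and $p>2$. Outside the ranges named in Corollary~\ref{C1}, continuity of $u_t$ at \emph{every} point is conditional on the elliptic statement that $\Sigma$ is empty. We know of no solution to \eqref{model} for which $\Sigma\ne\emptyset$.
\end{remark}

\begin{remark}
The boundedness of $u_t$ in Theorem~\ref{T1} is essentially the result of \cite{LLYZ}. We give a different proof, because we need the bound for our approximations and it follows quickly from the main lemma. The exponent $\alpha$ in Corollary~\ref{C1}(i) cannot exceed $\frac1{p-2}$, as is shown in the Appendix.
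\end{remark}

The proofs are based on one observation. Although $w=u_t$ does not control $\n u$ pointwise, it does so in the mean, because $\div\A(\n u)=w-f$. Where $w$ stays away from $f$, the gradient cannot remain small on a large set. For elliptic equations with a positive right hand side this effect was discovered by Damascelli and Sciunzi \cite{DS1,DS2}, who derived from it the summability of negative powers of $|\n u|$ and a Harnack inequality for the linearized operator. In our situation the right hand side is the unknown $w$ itself, and it has no sign. We therefore localize their estimate to a strip $\{w\in J\}$ by using a truncation of $w$ as a weight (Lemma~\ref{key}). All error terms turn out to be bounded by the natural energy of \eqref{lin0}. As a result, the \emph{unweighted} variation of $w$ across a strip is controlled by the degenerate energy, and this is enough to run De Giorgi's method. The constants are uniform on cylinders of radius $r$ in which $|\n u|^{p-1}\lesssim r\sup|w|$. The definition of $\Sigma$ and condition (G) serve only to provide such cylinders.

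\subsection{Auxiliary facts}

We denote by $\g$ various constants depending on the data $N,p,c_0,c_1$; any further dependence is indicated.

If $u$ solves \eqref{e0} in $Q_r^\la(x_0,t_0)$, then
\begin{equation}\label{scale}
\tilde u(x,t)=(\la r)^{-1}u(x_0+rx,\,t_0+\la^{2-p}r^2t)
\end{equation}
solves in $Q_1$ the equation with the vector field $\la^{1-p}\A(\la z)$. This field satisfies \eqref{str} with $\mu/\la$ in place of $\mu$, and it satisfies (G) if $\A$ does. The gradient is divided by $\la$, while $u_t$ and $f$ are multiplied by $r\la^{1-p}$. We may also replace $(u,\A(z),f)$ by $(-u,-\A(-z),-f)$, or $(u,f)$ by $(u-ct,f-c)$.

The first lemma collects two classical elliptic estimates in their scale invariant form. Part (i) is due to DiBenedetto \cite{DiB83} and Tolksdorf \cite{To}, and part (ii) to Serrin \cite{Se}.

\begin{lemma}\label{ell}
Let $\A$ satisfy \eqref{str} with $\mu\ge0$, and let $v\in W^{1,p}(B_{2r})$ satisfy $|\div\A(\n v)|\le M$ in $B_{2r}$.
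\begin{itemize}
\item[\rm(i)] With some $\alpha_1\in(0,1)$ depending on the data,
\[
\sup_{B_r}|\n v|+r^{\alpha_1}[\n v]_{C^{\alpha_1}(B_r)}\le\g\Big(r^{-1}\osc_{B_{2r}}v+(Mr)^{\frac1{p-1}}+\mu\Big).
\]
\item[\rm(ii)] If $\mu=0$ and $v\ge0$, then $\sup_{B_r}v\le\g\big(\inf_{B_r}v+M^{\frac1{p-1}}r^{p'}\big)$.
\end{itemize}
\end{lemma}

The next lemma is proved by the method of \cite{ATU}. We need the form in which the contribution of $M$ is kept separate.

\begin{lemma}\label{gap}
Let $\mu=0$, let {\rm(G)} hold, and put $\sigma'=\frac12\big(\sigma+\frac1{p-1}\big)$. If $|\n v|\le1$ and $|\div\A(\n v)|\le M$ in $B_1$, then
\[
\sup_{B_r}|\n v|\le\g\Big(|\n v(0)|+r^{\sigma'}+(Mr)^{\frac1{p-1}}\Big),\qquad 0<r\le1,
\]
where $\g$ also depends on $c_2$ and $\sigma$.
\end{lemma}

\begin{proof}
Suppose first that $M\le1$. Let $h$ solve $\div\A(\n h)=0$ in $B_1$ with $h=v$ on $\partial B_1$. Testing both equations by $v-h$ gives $\|\n v-\n h\|_{L^p(B_1)}\le\g M^{\frac1{p-1}}$. By the maximum principle and Lemma~\ref{ell}(i), both gradients are bounded by $\g$ in $C^{\alpha_1}(B_{1/2})$. Hence $\sup_{B_{1/2}}|\n v-\n h|\le\g M^s$ for some $s>0$, and (G) yields $\osc_{B_\vartheta}\n v\le\g(\vartheta^\sigma+M^s)$ for $\vartheta<\frac12$. We fix $\vartheta$, and then $M_0\le1$, so that
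\begin{equation}\label{onestep}
\sup_{B_\vartheta}|\n v|\le|\n v(0)|+\tfrac12\vartheta^{\sigma'}\qquad\text{if }M\le M_0 .
\end{equation}
For general $M$ put $\Lambda(r)=\max\{2|\n v(0)|,\,r^{\sigma'},\,(Mr/M_0)^{\frac1{p-1}}\}$, so that $\Lambda(\vartheta r)\ge\vartheta^{\sigma'}\Lambda(r)$. If $\sup_{B_r}|\n v|\le\Lambda(r)$, then \eqref{onestep}, applied to $v(r\,\cdot)/(r\Lambda(r))$, gives
\[
\sup_{B_{\vartheta r}}|\n v|\le|\n v(0)|+\tfrac12\vartheta^{\sigma'}\Lambda(r)\le\Lambda(\vartheta r).
\]
The assertion follows by induction, starting from $r=1$.
\end{proof}

By the H\"older and Sobolev inequalities, a nonnegative Lipschitz function $Z$ vanishing on the lateral boundary of a cylinder satisfies
\begin{equation}\label{sob}
\iint Z^{1+\frac1N}dx\,dt\le\g\Big(\sup_t\int Z\,dx+\iint|\n Z|\,dx\,dt\Big)^{1+\frac1N}.
\end{equation}
We also use the standard fact that $Y_{j+1}\le Cb^jY_j^{1+s}$, with $b>1$ and $s>0$, implies $Y_j\to0$ provided $Y_0\le C^{-1/s}b^{-1/s^2}$.

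\section{Proof of Theorems~\ref{T1} and~\ref{T3}}

\paragraph{A priori estimates.}
In this paragraph $\A$ and $f$ are smooth, \eqref{str} holds with some $\mu>0$, and $u$ is a smooth solution to \eqref{e0} in a neighbourhood of $\overline Q_1$ such that
\begin{equation}\label{norm}
\mu+|\n u|\le1\qquad\text{in }Q_1 .
\end{equation}
No constant will depend on $\mu$ or on derivatives of $f$. We put
\[
w=u_t,\qquad \ma=\partial\A(\n u),\qquad \om=(\mu+|\n u|)^{p-2}\in(0,1].
\]
Since $f$ does not depend on $t$, every function $v=b_1w+b_2$ with constants $b_1\ne0$ and $b_2$ satisfies
\begin{equation}\label{lin}
v_t=\div(\ma\n v),\qquad \langle\ma\xi,\xi\rangle\ge c_0\om|\xi|^2,\qquad|\ma|\le c_1\om .
\end{equation}
Let $\eta\ge0$ be a Lipschitz function vanishing near the parabolic boundary of $Q_1$. Testing \eqref{lin} by $(v-k)_+\eta^2$ and using $\om\le1$, we obtain
\begin{equation}\label{cacc}
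\sup_t\int(v-k)_+^2\eta^2dx+\iint\om|\n(v-k)_+|^2\eta^2dx\,dt\le\g\iint(v-k)_+^2\big(|\n\eta|^2+\eta|\eta_t|\big)dx\,dt .
\end{equation}

The following inequality, valid at each fixed time, is the main tool of the paper.

\begin{lemma}\label{key}
There exists $\delta\in(0,\frac12]$, depending on the data, with the following property. Let $m>0$ and $|f|\le\delta m$ in $B_1$. Let $J\subset(m,\infty)$ be an open interval, bounded or not, and $\varphi=\dist(w,\R\setminus J)$. Then for every $t\in(-1,0]$ and every Lipschitz function $\eta\ge0$ with compact support in $B_1$,
\begin{equation}\label{keyest}
m^2\int\frac{\varphi^2\eta^2}{\om}\,dx\le\g\int_{\{w\in J\}}\big(\om|\n w|^2\eta^2+\varphi^2|\n\eta|^2\big)dx .
\end{equation}
\end{lemma}

\begin{proof}
Put $F=\A(\n u)$, $\psi=\varphi^2\eta^2$ and $G=\eta|\n\varphi|+\varphi|\n\eta|$, so that $|\n\psi|\le2\sqrt\psi\,G$. Set
\[
X=\int\psi\,\om|D^2u|^2dx,\qquad Y=\int\psi\,\frac{w^2}{\om}\,dx,\qquad E=\int\om\,G^2dx .
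\]
On the set $\{\varphi>0\}=\{w\in J\}$ we have
\begin{equation}\label{onJ}
w\ge m,\qquad |f|\le\delta w,\qquad\varphi\le w,\qquad|\n w|=|\n\varphi|\ \text{ a.e.},
\end{equation}
where the third inequality holds because $0\notin J$. As $w-f=\div F$, it follows that $\frac12w\le|\div F|\le\g\om|D^2u|$ on this set. Therefore
\begin{equation}\label{YX}
Y\le\g X .
\end{equation}
We now compute $\int\div F\,\div(\psi\n u)\,dx$ in two ways. Integrating by parts twice and using $\partial_kF=\ma\n u_{x_k}$, we find that it equals
\[
\sum_{i,k}\int\partial_kF_i\,\partial_i(\psi u_{x_k})\,dx
=\sum_k\int\Big(\psi\langle\ma\n u_{x_k},\n u_{x_k}\rangle+u_{x_k}\langle\ma\n u_{x_k},\n\psi\rangle\Big)dx .
\]
By the equation it also equals
\[
-\int\psi\langle\n w,\n u\rangle\,dx-\int f\big(\psi\Delta u+\langle\n\psi,\n u\rangle\big)dx .
\]
Since $|\n u|\le1$, we obtain
\[
c_0X\le\g\int\om|D^2u||\n\psi|\,dx+\int\psi|\n w|\,dx+\g\int|f|\psi|D^2u|\,dx+\int|f||\n\psi|\,dx .
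\]
By \eqref{onJ} we have $\psi|\n w|=\varphi\sqrt\psi\,\eta|\n\varphi|\le w\sqrt\psi\,G$. Thus, by the Schwarz inequality, the four terms on the right hand side are bounded by $\g\sqrt{XE}$, $\sqrt{YE}$, $\g\delta\sqrt{XY}$ and $\sqrt{YE}$, respectively. Together with \eqref{YX} this gives $X\le\g\sqrt{XE}+\g\delta X$. For small $\delta$ we conclude that $X\le\g E$, and hence $Y\le\g E$. This implies \eqref{keyest}.
\end{proof}

From now on $\delta$ is the number from Lemma~\ref{key}. Let $v=b_1w+b_2$. We say that an open interval $J$ is \emph{admissible for $v$} if the corresponding interval of values of $w$ lies in $(m,\infty)$. Both sides of \eqref{keyest} are quadratic under such a change of variable. Hence \eqref{keyest} remains valid with $v$ in place of $w$ and $\varphi=\dist(v,\R\setminus J)$, whenever $J$ is admissible for $v$.

\begin{proposition}\label{bound}
We have $\sup_{Q_{1/2}}|w|\le\g K$, where $K=1+\sup_{B_1}|f|$.
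\end{proposition}

\begin{proof}
Put $W(r)=\|w\|_{L^2(Q_r)}$. Let $\frac34\le r<R\le1$ and $r'=\frac12(r+R)$. By \eqref{cacc} with $v=\pm w$ and $k=0$,
\[
\iint_{Q_{r'}}\om|\n w|^2dx\,dt\le\g(R-r)^{-2}W(R)^2 .
\]
We multiply the identity $w=\div\big(\A(\n u)-\A(0)\big)+f$ by $w\zeta^2$, where $\zeta(x)$ is a cut-off function between $B_r$ and $B_{r'}$, and integrate over $B_1\times(-r^2,0)$. Since $|\A(\n u)-\A(0)|\le c_1\sqrt\om$, we get $W(r)^2\le\g K(R-r)^{-1}W(R)$. Thus $W(r)\le\frac12W(R)+\g K(R-r)^{-1}$, and the usual iteration \cite[Lemma~6.1]{Gi} yields $W(\frac34)\le\g K$.

Next let $m=K/\delta$ and $k\ge m$, and set
\[
k_j=(2-2^{-j})k,\qquad r_j=\tfrac12+2^{-j-2},\qquad Y_j=\iint_{Q_{r_j}}(w-k_j)_+^2dx\,dt .
\]
Let $\eta$ be a cut-off function between $Q_{r_{j+1}}$ and $Q_{r_j}$. Put $\varphi=(w-k_{j+1})_+$ and $Z=\varphi^2\eta^2$. We have
\[
|\n Z|\le \om^{-1}Z+\om\big(\eta|\n\varphi|+\varphi|\n\eta|\big)^2 .
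\]
So Lemma~\ref{key} with $J=(k_{j+1},\infty)$ and \eqref{cacc} give $\sup_t\int Z\,dx+\iint|\n Z|\,dx\,dt\le\g4^jY_j$. Moreover, $|\{Z>0\}|\le4^{j+1}k^{-2}Y_j$. By \eqref{sob} and the H\"older inequality,
\[
Y_{j+1}\le\g\,16^jk^{-\frac2{N+1}}\,Y_j^{1+\frac1{N+1}} .
\]
As $Y_0\le\g K^2$, we have $Y_j\to0$ for $k=\g K$ with $\g$ large. Hence $w\le2k$ in $Q_{1/2}$. The lower bound follows by changing the sign of $u$.
\end{proof}

If $|f|\le1$, then Proposition~\ref{bound} and Lemma~\ref{ell}(i) bound $u(\cdot,t)$ in $C^{1,\alpha_1}(B_{1/4})$ for $-\frac14<t\le0$. Interpolating with the bound for $u_t$, we obtain
\begin{equation}\label{gradH}
|\n u(x,t)-\n u(y,s)|\le\g\big(|x-y|+|t-s|\big)^{\alpha_1/2}\qquad\text{in }Q_{1/8}.
\end{equation}

The next lemma is of De Giorgi type. Note that only a narrow band of levels has to be admissible. Outside this band $w$ may vanish or change sign.

\begin{lemma}\label{mass}
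For $m>0$ and $r\in(0,1]$ there exists $\nu(m,r)>0$, depending also on the data, with the following property. Let $|f|\le\delta m$, let $v=b_1w+b_2\le1$ in $Q_r$, and let $(0,\frac1{16})$ be admissible for $v$. If $|\{v>0\}\cap Q_r|\le\nu(m,r)$, then $v\le\frac1{16}$ in $Q_{r/2}$.
\end{lemma}

\begin{proof}
In this proof $\g$ depends also on $m$ and $r$. Put
\[
k_j=\tfrac1{16}(1-2^{-j}),\qquad s_j=\tfrac13(k_{j+1}-k_j),\qquad r_j=\tfrac r2(1+2^{-j}),\qquad Y_j=|\{v>k_j\}\cap Q_{r_j}| ,
\]
and let $\eta$ be a cut-off function between $Q_{r_{j+1}}$ and $Q_{r_j}$. Since $(v-k_j)_+\le1$, the right hand side of \eqref{cacc} with $k=k_j$ is at most $\g4^jY_j$. We apply Lemma~\ref{key} with $J=(k_j,k_{j+1})$. On the set $S=\{k_j+s_j<v<k_j+2s_j\}$ we have $\varphi\ge s_j$. Therefore $\iint_S\om^{-1}\eta^2dx\,dt\le\g s_j^{-2}4^jY_j$, and
\[
\iint_S|\n v|\eta^2dx\,dt\le\Big(\iint_S\frac{\eta^2}\om\,dx\,dt\Big)^{\frac12}\Big(\iint_S\om|\n v|^2\eta^2dx\,dt\Big)^{\frac12}\le\g s_j^{-1}4^jY_j .
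\]
Let $Z=\eta^2\min\{1,\,s_j^{-1}(v-k_j-s_j)_+\}$. Then $Z\le s_j^{-2}(v-k_j)_+^2\eta^2$, and the preceding estimates give
\[
\sup_t\int Z\,dx+\iint|\n Z|\,dx\,dt\le\g16^jY_j .
\]
As $Z=1$ on $\{v>k_{j+1}\}\cap Q_{r_{j+1}}$, inequality \eqref{sob} yields $Y_{j+1}\le\g(16^jY_j)^{1+\frac1N}$. Hence $Y_j\to0$ if $Y_0$ is small enough.
\end{proof}

We can now prove the main a priori estimate. The logarithmic function is used as in Moser's work \cite{Mo}.

\begin{proposition}\label{decay}
For every $m>0$ there exist $\theta\in(0,\frac14)$ and $\kappa\in(0,\frac12]$, depending on $m$ and the data, such that if
\[
\sup_{Q_1}|w|\ge2m\qquad\text{and}\qquad\sup_{B_1}|f|\le\delta m ,
\]
then $\osc_{Q_\theta}w\le(1-\kappa)\osc_{Q_1}w$.
\end{proposition}

\begin{proof}
In this proof $\g$ depends also on $m$. Changing the sign of $u$ if necessary, we assume that $M:=\sup_{Q_1}|w|=\sup_{Q_1}w$. We may also assume that $O:=\osc_{Q_1}w>0$. Put $h=O/8$. Then $h\le M/4$, so that $M-h>m$. Let $\nu_1=\nu(m,\frac12)$, and fix $\theta\in(0,\frac14)$ such that $4\theta^2|B_{1/2}|\le\nu_1/2$. We distinguish two cases.

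\smallskip
{\it Case 1}: $|\{w<M-\frac h2\}\cap Q_{1/2}|\le\nu_1$. The function $v_1=(M-\frac h2-w)/O$ does not exceed $1$. Its values in $(0,\frac1{16})$ correspond to $w\in(M-h,M-\frac h2)$, so this interval is admissible. By Lemma~\ref{mass}, $w\ge M-h$ in $Q_{1/4}$. Thus $\osc_{Q_\theta}w\le O/8$.

\smallskip
{\it Case 2}: $|\{w<M-\frac h2\}\cap Q_{1/2}|>\nu_1$. Put $v=(w-M+h)/h\le1$. The half-line $(0,\infty)$ is admissible for $v$. By the choice of $\theta$ there is a time $s\in(-\frac14,-4\theta^2]$ such that
\begin{equation}\label{goodtime}
|\{v(\cdot,s)<\tfrac12\}\cap B_{1/2}|\ge\nu_1 .
\end{equation}
Lemma~\ref{key} with $J=(0,\infty)$ and \eqref{cacc} with $k=0$ give
\begin{equation}\label{invw}
\iint_{Q_{3/4}\cap\{v>1/2\}}\om^{-1}dx\,dt\le\g .
\end{equation}
For a small $\epsilon>0$ set
\[
\Psi=\log^+\frac1{2(1+\epsilon-v)},\qquad \ell=\log\frac1{2\epsilon}\ge1 .
\]
Then $0\le\Psi\le\ell$, and $\Psi=0$ where $v\le\frac12$. As a function of $v$, $\Psi$ satisfies $\Psi''\ge(\Psi')^2$, and this inequality is preserved if the positive part is replaced by a smooth convex function with derivative in $[0,1]$. Testing \eqref{lin} by $\Psi'(v)\zeta^2$, where $\zeta\in C^1_c(B_1)$, we therefore obtain, for $s<t\le0$,
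\begin{equation}\label{log}
\int\Psi(t)\zeta^2dx+\frac{c_0}2\int_s^t\!\!\int\om|\n\Psi|^2\zeta^2dx\,d\tau\le\int\Psi(s)\zeta^2dx+\g\int|\n\zeta|^2dx .
\end{equation}

First take $\zeta=1$ on $B_{3/4}$. The right hand side of \eqref{log} is at most $\g\ell$, so by \eqref{invw} and the Schwarz inequality
\begin{equation}\label{TV}
\int_s^0\!\!\int_{B_{3/4}}|\n\Psi|\,dx\,dt\le\g\sqrt\ell .
\end{equation}
Next take $0\le\zeta\le1$ supported in $B_{3/4}$ with $\zeta=1$ on $B_{1/2}$. Let $\overline\Psi(t)$ be the mean value of $\Psi(\cdot,t)$ with respect to $\zeta^2dx$. By \eqref{goodtime} and \eqref{log},
\[
\overline\Psi(t)\le(1-c)\ell+\g\qquad\text{for }s<t\le0,\qquad\text{where } c=\nu_1/|B_1| .
\]
On the set $\{v>1-\epsilon\}$ we have $\Psi\ge\ell-\log2$. Hence $\Psi-\overline\Psi\ge c\ell/2$ on this set if $\ell$ is large. The Poincar\'e inequality in $L^1(B_{3/4})$ and \eqref{TV} now yield
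\[
|\{v>1-\epsilon\}\cap Q_{2\theta}|\le\frac2{c\ell}\int_s^0\!\!\int_{B_{3/4}}|\Psi-\overline\Psi|\,dx\,dt\le\frac\g{\sqrt\ell}.
\]
We fix $\epsilon$, depending only on $m$ and the data, so small that the right hand side does not exceed $\nu(m,2\theta)$. Lemma~\ref{mass}, applied to $(v-1+\epsilon)/\epsilon$, shows that $v\le1-\frac{15}{16}\epsilon$ in $Q_\theta$. Thus $\osc_{Q_\theta}w\le(1-\frac{15}{128}\epsilon)O$.
\end{proof}

\paragraph{Approximation.}
Now let $u$ be a weak solution to \eqref{e0}, and fix a cylinder $Q\Subset\Om_T$. Let $\A_\eps$ and $f_\eps$ be the standard mollifications of $\A$ and $f$. Then $\A_\eps$ satisfies \eqref{str} with $\mu=\eps$ and with constants depending only on the data. By the theory of monotone operators \cite{Li} there is a solution $u^\eps$ to
\[
u^\eps_t-\div\A_\eps(\n u^\eps)=f_\eps\quad\text{in }Q,\qquad u^\eps=u\quad\text{on the parabolic boundary of }Q .
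\]
Testing the difference of the two equations by $u^\eps-u$ shows that $u^\eps\to u$ and $\n u^\eps\to\n u$ in $L^p(Q)$. The gradients $\n u^\eps$ are locally bounded uniformly in $\eps$ (see \cite[Chap.~VIII]{DiB}, \cite{LSS,KM}), and therefore $u^\eps$ is smooth in $Q$ by the classical theory \cite{LaSU}.

After the scaling \eqref{scale} with large $\la$, condition \eqref{norm} holds, so Proposition~\ref{bound} and \eqref{gradH} apply. Consequently $w^\eps=u^\eps_t$ is locally bounded uniformly in $\eps$, and
\begin{equation}\label{conv}
\n u^\eps\to\n u\ \text{ locally uniformly},\qquad w^\eps\to w=u_t\ \text{ weakly$^*$ in }L^\infty_{loc}(Q).
\end{equation}
Passing to the limit in the equation at a fixed time, we also see that
\begin{equation}\label{slice}
\div\A(\n u(\cdot,t))\ \text{ is locally bounded for every }t,\text{ locally uniformly in }t .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T1}]
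The boundedness of $u_t$ has just been shown. For $(x_0,t_0)\in Q$ define
\[
\mathcal O(x_0,t_0)=\inf_U\,\limsup_{\eps\to0}\,\osc_Uw^\eps<\infty,
\]
where $U$ runs over the neighbourhoods of $(x_0,t_0)$. By \eqref{conv}, continuity of $u_t$ at $(x_0,t_0)$ will follow once we prove that
\begin{equation}\label{Ozero}
\mathcal O(x_0,t_0)=0\qquad\text{if }(x_0,t_0)\notin\Sigma .
\end{equation}

If $\n u(x_0,t_0)\ne0$, then equation \eqref{lin} for $w^\eps$ is uniformly parabolic near $(x_0,t_0)$, uniformly in small $\eps$. In this case \eqref{Ozero} follows from the De Giorgi--Nash theorem \cite[Chap.~III]{LaSU}.

Let $\n u(x_0,t_0)=0$. Subtracting $f(x_0)t$ from $u$ and $u^\eps$, we may assume that $f(x_0)=0$. Since $(x_0,t_0)\notin\Sigma$, there is a sequence $r_j\to0$ with $\osc_{B_{2r_j}(x_0)}u(\cdot,t_0)\le Cr_j^{p'}$. As $u_t$ is bounded, the same estimate with a larger $C$ holds at all times $|t-t_0|\le r_j^{p'}$. By \eqref{slice} and Lemma~\ref{ell}(i) there is $L\ge1$, independent of $j$, such that
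\[
|\n u|\le\tfrac12\la_j\quad\text{in }B_{r_j}(x_0)\times[t_0-r_j^{p'},t_0+r_j^{p'}],\qquad\text{where }\la_j=(Lr_j)^{\frac1{p-1}} .
\]
Note that $\tau_j:=\la_j^{2-p}r_j^2\le r_j^{p'}$. Fix $m>0$, let $\theta$ and $\kappa$ be given by Proposition~\ref{decay}, and put
\[
U_j=Q_{r_j}^{\la_j}\big(x_0,t_0+\tfrac12\theta^2\tau_j\big),\qquad U_j'=Q_{\theta r_j}^{\la_j}\big(x_0,t_0+\tfrac12\theta^2\tau_j\big).
\]
Both are neighbourhoods of $(x_0,t_0)$, and they shrink to this point as $j\to\infty$. The scaling \eqref{scale} maps $U_j$ onto $Q_1$ and divides $w^\eps$ and $f_\eps$ by $L$. If $j$ is large, and $\eps$ is small depending on $j$, then the rescaled $u^\eps$ satisfies \eqref{norm} and $|f_\eps|\le\delta mL$ in $B_{r_j}(x_0)$. Either $\sup_{U_j}|w^\eps|<2mL$, or Proposition~\ref{decay} applies. In both cases
\begin{equation}\label{alt}
\osc_{U_j'}w^\eps\le\max\Big\{4mL,\ (1-\kappa)\osc_{U_j}w^\eps\Big\}.
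\end{equation}
Letting $\eps\to0$ and then $j\to\infty$, we get $\mathcal O\le\max\{4mL,(1-\kappa)\mathcal O\}$ at $(x_0,t_0)$. Hence $\mathcal O(x_0,t_0)\le4mL$. Since $m$ is arbitrary, \eqref{Ozero} follows.

It remains to discuss the sections of $\Sigma$. Fix $t$ and write $v=u(\cdot,t)$. If $x_0$ is a point of local extremum of $v$, then \eqref{slice} and Lemma~\ref{ell}(ii), applied to $\pm(v-v(x_0))$, give $\osc_{B_r(x_0)}v\le Cr^{p'}$. So $(x_0,t)\notin\Sigma$.

Now let $(x_0,t)\in\Sigma$ and $\Lambda(r)=\sup_{B_r(x_0)}|\n v|$. Then $\Lambda(r)^{p-1}/r\to\infty$ as $r\to0$. There is a sequence $r_j\to0$ with $\Lambda(r_j/2)\ge\frac14\Lambda(2r_j)$, for otherwise $\Lambda(r)=O(r)$. By Lemma~\ref{ell}(i), $r_j^{\alpha_1}[\n v]_{C^{\alpha_1}(B_{r_j}(x_0))}\le\g\Lambda(r_j/2)$ for large $j$. Hence $B_{r_j}(x_0)$ contains a ball of radius $r_j/\g$ in which $\n v\ne0$. Thus $x_0$ belongs to the set $\{\n v=0\}$ but is not a point of density of it. Such points form a set of measure zero.
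\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Fix $t_0<0$ and put $V_R=Q_R^{\la(R)}(0,t_0)$, where $\la(R)=(LR)^{\frac1{p-1}}$. By the growth condition there is $L\ge1$ such that $|\n u|\le\frac12\la(R)$ in $V_R$ for all $R\ge1+|t_0|^{1/p'}$. Fix such a radius $R$ and a number $m>0$. Let $\theta$ and $\kappa$ be given by Proposition~\ref{decay}, and define $\rho$ by $\rho^{p'}=\theta^2$. Then $V_{\rho r}\subset Q_{\theta r}^{\la(r)}(0,t_0)$ for every $r$.

Given $k\ge1$, we construct $u^\eps$ in a cylinder containing the closure of $V_{\rho^{-k-1}R}$. For small $\eps$, Proposition~\ref{bound} gives $|w^\eps|\le\g L$ in $V_{\rho^{-k}R}$. Applying the alternative \eqref{alt} $k$ times, we obtain
\[
\osc_{V_R}w^\eps\le\max\{4mL,\ \g L(1-\kappa)^k\}.
\]
We let $\eps\to0$, then $k\to\infty$, and then $m\to0$. It follows that $u_t$ is constant in $V_R$, where $R$ is arbitrarily large and $t_0<0$ is arbitrary.
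\end{proof}

\section{H\"older continuity of the time derivative. Proof of Theorem~\ref{T2}}

In this section constants may also depend on $c_2$, $\sigma$ and $\beta$. By \eqref{slice} and Lemma~\ref{gap}, $\Sigma=\emptyset$. Therefore \eqref{Ozero} holds at every point. Together with \eqref{conv} this shows that $w=u_t$ is continuous and that $w^\eps\to w$ locally uniformly. Consequently the a priori estimates pass to the limit in the following form.

\begin{lemma}\label{limit}
Let $u$ be a solution to \eqref{e0} in a neighbourhood of $\overline Q_1$, with $|\n u|\le\frac12$ in $Q_1$ and $|f|\le1$ in $B_1$. Then $|w|\le\g$ in $Q_{1/2}$, and the following holds.
\begin{itemize}
\item[\rm(i)] If $\sup_{Q_1}|w|\ge3m$ and $|f|\le\frac12\delta m$, then $\osc_{Q_\theta}w\le(1-\kappa)\osc_{Q_1}w$, where $\theta$ and $\kappa$ are as in Proposition~\ref{decay}.
\item[\rm(ii)] If $|\n u(0,0)|\ge c_*>0$, then $\osc_{Q_r}w\le\g_*r^{\alpha_0}\osc_{Q_1}w$ for $0<r\le1$, where $\g_*$ and $\alpha_0\in(0,1)$ depend on $c_*$ and the data.
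\end{itemize}
\end{lemma}

\begin{proof}
The bound for $w$ and assertion (i) follow from Propositions~\ref{bound} and~\ref{decay}. In case (ii), \eqref{gradH} shows that $|\n u^\eps|\ge c_*/2$ for small $\eps$ in a cylinder $Q_\vartheta$, with $\vartheta$ depending only on $c_*$ and the data. The De Giorgi--Nash theorem then applies to \eqref{lin} in $Q_\vartheta$.
\end{proof}

The H\"older continuity of $\n u$ is contained in \eqref{gradH}. Near any point of $\Om_T$ the normalization in Theorem~\ref{T2} is achieved by the scaling \eqref{scale} with large $\la$. So it suffices to prove \eqref{main-est}.

Fix $(x_0,t_0)\in Q_{1/4}$. Subtracting $f(x_0)t$ from $u$, we may assume that
\[
|f(x)|\le|x-x_0|^\beta,\qquad |w|\le\g_0\quad\text{in }Q^1_{1/4}(x_0,t_0).
\]
Let $L\ge1$ and $\rho\in(0,\frac14)$ be numbers to be chosen, and let $\theta$ and $\kappa$ correspond to $m=\frac1{15L}$. Put $O_0=\max\{2\g_0,\,30/\delta\}$ and, for $j\ge0$,
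\[
O_j=(1-\kappa)^jO_0,\qquad M_j=|w(x_0,t_0)|+O_j,\qquad r_j=\tfrac14\rho^j,\qquad \la_j=(LM_jr_j)^{\frac1{p-1}},
\]
\[
U_j=Q_{r_j}^{\la_j}(x_0,t_0).
\]
Since $\frac12M_j\le M_{j+1}\le M_j$, we have
\begin{equation}\label{ratio}
(\rho/2)^{\frac1{p-1}}\le\la_{j+1}/\la_j\le1 .
\end{equation}
Consider the statement
\begin{equation}\label{Hj}
|\n u|\le\tfrac12\la_j\quad\text{in }U_j,\qquad\osc_{U_j}w\le O_j .
\end{equation}
It holds for $j=0$, because $\la_0\ge1$ and $O_0\ge2\g_0$.

\begin{lemma}\label{step}
The numbers $L$, $\rho$ and $c_*>0$ can be chosen, independently of $u$ and $(x_0,t_0)$, so that \eqref{Hj} and the inequality $|\n u(x_0,t_0)|\le c_*\la_j$ imply \eqref{Hj} with $j+1$ in place of $j$.
\end{lemma}

\begin{proof}
We require that
\begin{equation}\label{rho1}
\rho^\beta\le\tfrac12,\qquad 2\rho^{p'}\le\theta^2 .
\end{equation}
The first condition gives $|f|\le\delta O_j/30$ in $B_{r_j}(x_0)$. By \eqref{Hj}, $|w|\le M_j$ in $U_j$. Let $\tilde u$ be the function \eqref{scale} associated with $U_j$, and let $\tilde w$, $\tilde f$ and $\tilde\A$ be the corresponding rescaled quantities. Then, in $Q_1$,
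\begin{equation}\label{tilde}
|\n\tilde u|\le\frac12,\qquad|\tilde w|\le\frac1L,\qquad|\tilde f|\le\frac{\delta}{30L}=\frac{\delta m}2,\qquad|\div\tilde\A(\n\tilde u)|\le\frac2L .
\end{equation}
The cylinder $U_{j+1}$ is transformed into $B_\rho\times(-\tau,0]$, where by \eqref{ratio}
\[
\tau=(\la_j/\la_{j+1})^{p-2}\rho^2\le2\rho^{p'} .
\]
By \eqref{rho1} this cylinder is contained in $Q_\theta$.

We first estimate the oscillation. If $\sup_{U_j}|w|\le\frac14O_j$, then $\osc_{U_{j+1}}w\le\frac12O_j\le O_{j+1}$. Otherwise
\[
\sup_{U_j}|w|\ge\max\{|w(x_0,t_0)|,\tfrac14O_j\}\ge\tfrac15M_j ,
\]
that is, $\sup_{Q_1}|\tilde w|\ge3m$. Then Lemma~\ref{limit}(i) gives $\osc_{U_{j+1}}w\le(1-\kappa)O_j=O_{j+1}$.

Next we estimate the gradient. Put
\[
D=|\n\tilde u(0,0)|+\rho^{\sigma'}+(\rho/L)^{\frac1{p-1}} .
\]
By \eqref{tilde} and Lemma~\ref{gap}, $\osc_{B_{2\rho}}\tilde u(\cdot,0)\le\g\rho D$. For $-\tau<t\le0$ we have $|\tilde u(\cdot,t)-\tilde u(\cdot,0)|\le2\rho^{p'}/L\le2\rho D$. So Lemma~\ref{ell}(i), applied at each of these times, yields
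\[
|\n\tilde u|\le\g_1D\qquad\text{in }B_\rho\times(-\tau,0],
\]
with $\g_1\ge1$ \emph{independent of $L$ and $\rho$}. We now choose $L=2(6\g_1)^{p-1}$, which fixes $m$, $\theta$ and $\kappa$. Since $\sigma'>\frac1{p-1}$, we can then choose $\rho$ satisfying \eqref{rho1} and
\[
\rho^{\sigma'}\le c_*:=\frac1{6\g_1}\Big(\frac\rho2\Big)^{\frac1{p-1}} .
\]
With these choices each of the three terms of $D$ is at most $c_*$. By \eqref{ratio}, $\g_1D\le\frac12\la_{j+1}/\la_j$. This is the required bound for $\n u$ in $U_{j+1}$.
\end{proof}

Let $J$ be the first index with $|\n u(x_0,t_0)|>c_*\la_J$, and let $J=\infty$ if there is none. By Lemma~\ref{step}, \eqref{Hj} holds for all finite $j\le J$. Define $\alpha_2>0$ by $\rho^{\alpha_2}=1-\kappa$, so that $O_j=O_0(4r_j)^{\alpha_2}$. Since $\la_j\le\la_0$, we have $Q_r^{\la_0}(x_0,t_0)\subset Q_r^{\la_j}(x_0,t_0)$ for all $r$ and $j$. If $r_{j+1}<r\le r_j$ with $j<J$, it follows that
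\[
\osc_{Q_r^{\la_0}(x_0,t_0)}w\le O_j\le\g r^{\alpha_2}.
\]
If $J<\infty$ and $r\le r_J$, then Lemma~\ref{limit}(ii), applied to the function \eqref{scale} associated with $U_J$, gives
\[
\osc_{Q_r^{\la_0}(x_0,t_0)}w\le\g_*(r/r_J)^{\alpha_0}O_J\le\g r^{\min\{\alpha_0,\alpha_2\}} .
\]
The point $(x_0,t_0)\in Q_{1/4}$ was arbitrary, and $\la_0\le\g$. Hence \eqref{main-est} holds with $\alpha=\frac12\min\{\alpha_0,\alpha_2\}$. Decreasing $\alpha$ to at most $\alpha_1/2$, we also cover the spatial gradient. \qed

\renewcommand\thesection{\Alph{section}}
\setcounter{section}{0}

\section{Appendix: Examples}

Two classical solutions to \eqref{model} with $f=0$ mark the limits of the above results.

\begin{example}
The travelling wave
\[
u(x,t)=\Big(\frac{p-2}{p-1}\,(x_1+t)_+\Big)^{\frac{p-1}{p-2}}
\qquad\text{has}\qquad
u_t=\Big(\frac{p-2}{p-1}\,(x_1+t)_+\Big)^{\frac1{p-2}} .
\]
It is a solution because $u_t=u_{x_1}$ and $u_{x_1}^{p-1}=u$. For $p>3$ the time derivative is not Lipschitz continuous, and the exponent $\alpha$ in Corollary~\ref{C1}{\rm(i)} necessarily tends to $0$ as $p\to\infty$.
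\end{example}

\begin{example}
The function
\[
u(x,t)=t+\frac1{p'}\,N^{-\frac1{p-1}}|x|^{p'}
\]
is a solution with $u_t=1$. Thus $u_t$ need not vanish where $\n u=0$, and continuity of $u_t$ does not come with boundedness of $D^2u$. The oscillation of $u(\cdot,t)$ over $B_r(0)$ is exactly of order $r^{p'}$, so the borderline rate covered by Theorem~\ref{T1} does occur.
\end{example}

\end{document}
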